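\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{nosep,label=(\roman*),leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\MOL}{\mathsf{MOL}}
\newcommand{\HQ}{\mathsf{H10}(\mathbb{Q})}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lat}{\mathrm{L}}
\newcommand{\T}{\mathsf{T}}

\title{Modular ortholattices are generated by the finite-dimensional ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an identity which holds in all finite-dimensional modular ortholattices holds in every modular ortholattice. Equivalently, every modular ortholattice embeds into an atomic one. This answers an old question about the quantum logic of Birkhoff and von Neumann. The method is a noncommutative version of the Amer--Brumer theorem: if a family of forms has no common nontrivial zero, then its generic combination over the free skew field is anisotropic. By the same method, every algebra with a proper involution acts faithfully on an anisotropic hermitian space, and the equational theory of modular ortholattices is Turing equivalent to Hilbert's tenth problem over the rationals.
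\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two questions about the variety $\MOL$ of modular ortholattices have been open for decades: whether it is generated by its finite-dimensional members, and whether its equational theory is decidable. In this paper we answer the first in the affirmative. We also show that the second is equivalent to Hilbert's tenth problem over $\Q$.

Both results come from translating lattice terms into finitely many orthogonality conditions on vectors. Herrmann and Roddy \cite{HR99,HR00} used finite sets of witnesses in this way for lattices that already come with an underlying geometry, such as an inner product space. A general modular ortholattice comes with no such space. What it supplies, through coordinatization, is a form with values in a ring. The difficulty is to replace this ring by a division ring without creating isotropic vectors.

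Our tool for doing so is Cohn's \emph{free field} \cite{Cohn95,Cohn06}. A theorem of Amer \cite{Amer} and Brumer \cite{Brumer} says that two quadratic forms $q_1,q_2$ over a field $k$ have a common nontrivial zero exactly when $q_1+Tq_2$ is isotropic over $k(T)$. The corresponding statement for three forms and commuting indeterminates is false. We prove that it holds for any number of forms once the indeterminates are not allowed to commute.

Section \ref{sec:history} recalls the background, and Section \ref{sec:results} states the results. Section \ref{sec:prelim} collects the facts we import. In Section \ref{sec:generic} we construct the generic space of a pairing and prove that it is anisotropic. Section \ref{sec:fd} contains the proof of the main theorem, and Section \ref{sec:h10} treats the decision problem. We close with open problems in Section \ref{sec:open} and a note on methodology in Section \ref{sec:method}.

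\subsection{Brief history of modular quantum logic}\label{sec:history}

A \emph{modular ortholattice} (MOL) is a bounded modular lattice with an order-reversing involution $a\mapsto a'$ such that $a\wedge a'=0$. Its \emph{dimension} is its height as a lattice. Birkhoff and von Neumann \cite{BvN} proposed these structures as the propositional calculus of quantum mechanics. The basic examples are the subspace lattices of finite-dimensional inner product spaces and the projection lattices of finite von Neumann algebras. The following results frame our questions.
\begin{enumerate}
\item Frink \cite{Frink} embedded every complemented modular lattice into the subspace lattice of a projective space, which is complete and atomic. His construction does not carry an orthocomplementation along.
\item Kaplansky \cite{Kap} proved that complete MOLs are continuous geometries, and there are MOLs with no complete modular extension \cite{BR}. So completeness is too much to ask for in an analogue of Frink's theorem.
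\item Herrmann and Roddy \cite{HR99,HR00,HR14} proved that a MOL embeds into an \emph{atomic} MOL if and only if it lies in the variety generated by the finite-dimensional MOLs. They called such lattices \emph{proatomic}.
\item Herrmann \cite{Her10} proved that projection lattices of finite von Neumann factors lie in this variety.
\end{enumerate}
\medskip
This work left the general case open.

\begin{problem}[Finite-dimensional generation]\label{prob:gen}
Is $\MOL$ generated by its finite-dimensional members? Equivalently, does every MOL embed into an atomic MOL?
\end{problem}

There is a parallel question for rings. Goodearl, Menal and Moncasi \cite{GMM} showed that free regular rings are residually artinian. For rings with involution, Micol \cite{Micol} and Herrmann and Semenova \cite{HS} related approximation by artinian rings to the existence of representations by operators.

\begin{problem}[Representability]\label{prob:ring}
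Does every subdirectly irreducible $*$-regular ring have a faithful representation on an anisotropic hermitian space over a division ring?
\end{problem}

On the algorithmic side, Roddy \cite{Roddy} constructed a finitely presented MOL with unsolvable word problem. This concerns implications between equations, and does not settle the case of identities. The distinction matters: the identities common to all finite-dimensional complex Hilbert spaces are decidable \cite{Her10} (see also \cite{Harding}).

\begin{problem}[Decidability]\label{prob:dec}
Is the equational theory of $\MOL$ decidable?
\end{problem}

\subsection{Main results and consequences}\label{sec:results}

Our central result, proved as Theorem \ref{thm:main}, answers Problem \ref{prob:gen}.

\begin{theorem}\label{thm:A}
The variety $\MOL$ is generated by its finite-dimensional members. An identity which fails in some MOL fails in one whose dimension is at most linear in the length of the identity.
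\end{theorem}

By the theorem of Herrmann and Roddy in item (iii) above, we obtain the analogue of Frink's theorem.

\begin{corollary}\label{cor:atomic}
Every modular ortholattice embeds into an atomic modular ortholattice.
\end{corollary}

Problem \ref{prob:ring} also has a positive answer (Theorem \ref{thm:rep} and Corollary \ref{cor:artinian}).

\begin{theorem}\label{thm:B}
Every subdirectly irreducible $*$-regular ring has a faithful representation on an anisotropic hermitian space. The variety of $*$-regular rings is generated by its simple artinian members.
\end{theorem}

Finally, let $\HQ$ be the set of integer polynomials, in any number of variables, that have a rational zero. The following is Theorem \ref{thm:h10}.

\begin{theorem}\label{thm:C}
The equational theory of $\MOL$ is Turing equivalent to $\HQ$. In particular, from an integer polynomial $f$ one can compute an identity which holds in all MOLs if and only if $f$ has a rational zero.
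\end{theorem}

Thus Problem \ref{prob:dec} has the same answer as Hilbert's tenth problem over $\Q$. We prove this equivalence only, and make no claim about the latter problem. Theorems \ref{thm:A} and \ref{thm:B} do not depend on it.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Gratzer} for lattice theory. Rings have a unit, and fields are commutative, except in the name ``free field''.

\subsection{Ortholattices and terms}

In a MOL, $a\le b$ implies $b=a\vee(b\wedge a')$. This has three standard consequences.
\begin{enumerate}
\item Every interval $[0,u]$ is a MOL under $b\mapsto b'\wedge u$.
\item Every lattice congruence $\theta$ respects $'$. Indeed, if $a\le b$ and $a\,\theta\, b$, then $b\wedge a'\,\theta\,0$, and so $a'=b'\vee(b\wedge a')$ is congruent to $b'$.
\item An identity $s_1=s_2$ is equivalent to $(s_1\vee s_2)\wedge(s_1\wedge s_2)'=0$.
\end{enumerate}
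\medskip
Call a term $t$ \emph{satisfiable in $L$} if it takes a nonzero value in $L$, and \emph{satisfiable} if it is satisfiable in some MOL. By (iii), it suffices to study satisfiability.

A \emph{literal} is a variable $x$ or its complement $x'$. A term is \emph{normal} if it is built from literals by $\wedge$ and $\vee$. De Morgan's laws convert every term into a normal one, with $0$ and $1$ written as $x\wedge x'$ and $x\vee x'$. For a normal term $t$, let $|t|$ be the number of occurrences of literals in it.

Suppose that each literal $\ell$ is assigned a subgroup $A_\ell$ of a fixed abelian group. We write $t[A]$ for the subgroup obtained by reading $\wedge$ as intersection and $\vee$ as sum. It is monotone in each $A_\ell$, and $f(t[A])\subseteq t[f(A)]$ for every additive map $f$.

\begin{lemma}[Finite witnesses]\label{lem:witness}
If $v\in t[A]$, there are subsets $Y_\ell\subseteq A_\ell$, of total size at most $|t|$, such that $v\in t[A^0]$, where $A^0_\ell$ is the subgroup generated by $Y_\ell$.
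\end{lemma}
\begin{proof}
Use induction on $t$. For a literal take $\{v\}$. For $t_1\wedge t_2$ take the union of the witnesses for $v$ in $t_1$ and in $t_2$. For $t_1\vee t_2$ write $v=v_1+v_2$ with $v_i\in t_i[A]$, and take the union of the witnesses for $v_1$ and $v_2$.
\end{proof}

\subsection{Hermitian spaces and regular rings}

Let $D$ be a division ring with an involution $*$. A \emph{hermitian space} is a right $D$-vector space $H$ with a biadditive form satisfying
\[
\langle x\lambda,y\mu\rangle=\lambda^*\langle x,y\rangle\mu
\qquad\text{and}\qquad
\langle y,x\rangle=\langle x,y\rangle^*.
\]
It is \emph{anisotropic} if $\langle x,x\rangle\neq0$ for $x\ne0$. In that case $H=U\oplus U^\perp$ for every finite-dimensional subspace $U$, and we write $P_U$ for the orthogonal projection onto $U$. If $H$ is also finite-dimensional, its subspaces form a MOL $\Lat(H)$.

An involution on a ring $R$ is \emph{proper} if $x^*x=0$ implies $x=0$. A \emph{$*$-regular ring} is a von Neumann regular ring with a proper involution. Equivalently, every $a\in R$ has a (unique) \emph{Moore--Penrose inverse} $a^+$, meaning that $aa^+a=a$, that $a^+aa^+=a^+$, and that $aa^+$ and $a^+a$ are self-adjoint. With $^+$ as an operation, $*$-regular rings form a variety. The principal right ideals of such a ring form a MOL $\Lat(R)$ under sum, intersection and
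\[
J'=\{y\in R: x^*y=0\text{ for all }x\in J\}.
\]

Elements $c_1,\dots,c_n$ of a modular lattice are \emph{independent} if $(c_1\vee\dots\vee c_{i-1})\wedge c_i=0$ for all $i\geq 2$. They form an \emph{$n$-frame} if, in addition, their join is $1$ and, for each $i\ge2$, the elements $c_1$ and $c_i$ have a common complement in $[0,c_1\vee c_i]$.

\begin{theorem}[Coordinatization; von Neumann {\cite[Part II]{vN}}, see also \cite{Maeda}]\label{thm:vN}
A MOL with an $n$-frame for some $n\ge4$ is isomorphic, as an ortholattice, to $\Lat(R)$ for a $*$-regular ring $R$.
\end{theorem}

\begin{lemma}[Prime quotients]\label{lem:prime}
Let $R$ be $*$-regular and let $0\neq v\in R$. There is a two-sided ideal $I=I^*$ with $v\notin I$ such that $R/I$ is $*$-regular and is an algebra over a prime field.
\end{lemma}
\begin{proof}
The idempotent $e=vv^+$ is nonzero. Let $I$ be maximal among the two-sided ideals that omit $e$. Then $v\notin I$. The product of two ideals properly containing $I$ contains $e^2=e$, so $I$ is prime.

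Since $x=(x^+)^*x^*x$, we have $x\in I$ whenever $x^*x\in I$. Applied to $x^*$, this shows that $I=I^*$. It also shows that the involution of the regular ring $R/I$ is proper.

An integer $n$ that is nonzero in the prime ring $R/I$ is central, hence not a zero divisor. From $n=nn^+n$ it follows that $n$ is invertible.
\end{proof}

\subsection{Frink's points}\label{sec:frink}

Let $L$ be a MOL, and let $F$ be the lattice of its filters, ordered by reverse inclusion. Then $F$ is modular. It contains $L$ as a sublattice via principal filters, so that $f\le a$ means $a\in f$. Joins in $F$ are intersections, and $f\wedge g=0$ holds exactly when $a\wedge b=0$ for some $a\in f$ and $b\in g$. We call the atoms of $F$ \emph{points}. By Zorn's lemma, every nonzero element of $L$ lies above a point.

Write $p\approx q$ if $p=q$ or there is a third point below $p\vee q$. As in any modular lattice, $\approx$ is an equivalence relation on the atoms. Moreover, if $w$ is a finite join of points, then every point below $w$ is equivalent to one of them, and every element below $w$ is a join of points \cite[Ch.~V]{Gratzer}.

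\begin{lemma}[Splitting a point; Frink \cite{Frink}]\label{lem:frink}
Let $a,b\in L$, and let $p\le a\vee b$ be a point below neither $a$ nor $b$. There are points $q\le a$ and $r\le b$ with $p\le q\vee r$ and $q\approx p\approx r$.
\end{lemma}
\begin{proof}
Replacing $b$ by $b\wedge(a\wedge b)'$, we may assume that $a\wedge b=0$. Put $q=a\wedge(p\vee b)$ and $r=b\wedge(p\vee a)$. By modularity $q\vee b=p\vee b$, which covers $b$. As $q\wedge b=0$, the element $q$ is a point. The same holds for $r$. Finally $q\vee r=(p\vee a)\wedge(p\vee b)\ge p$, and $p,q,r$ are distinct.
\end{proof}

\subsection{Free fields}

Let $W$ be a vector space over a field $k$, and let $k\langle W\rangle$ be its tensor algebra, that is, the free algebra on a basis of $W$. A matrix over $k\langle W\rangle$ is \emph{scalar} if its entries lie in $k$, and \emph{linear} if they lie in $k\oplus W$. An $N\times N$ matrix is \emph{full} if it is not the product of an $N\times(N-1)$ and an $(N-1)\times N$ matrix.

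\begin{theorem}[The free field; Cohn]\label{thm:cohn}
The $k$-algebra $D$ obtained from $k\langle W\rangle$ by universally inverting all full matrices is a division ring containing $k\langle W\rangle$. It has the following properties.
\begin{enumerate}
\item Every element of $D$ has the form $cA^{-1}e$, where $A$ is a full linear matrix, $c$ is a scalar row and $e$ is a scalar column.
\item If a linear $N\times N$ matrix $M$ is not invertible over $D$, there are subspaces $U,U'\subseteq k^N$ with $\dim U+\dim U'>N$ such that $u'^{\T}Mu=0$ for all $u\in U$ and $u'\in U'$.
\end{enumerate}
\end{theorem}

For the construction see \cite[Ch.~7]{Cohn06}, and for (i) see \cite{CR}. Item (ii) says that a non-full linear matrix becomes hollow after scalar changes of bases; see \cite[Cor.~6.3.6]{Cohn95} and \cite{FR}. None of this requires $k$ to be infinite.

Suppose that $W$ carries a $k$-linear map $*$ with $w^{**}=w$. Then $(w_1\cdots w_r)^*=w_r^*\cdots w_1^*$ defines an involution of $k\langle W\rangle$. The conjugate transpose of a full matrix is full, so by the universal property this involution extends uniquely to $D$.

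For a subspace $U\subseteq k^N$, let $U_D\subseteq D^N$ be its right $D$-span. Since $U_D=U\otimes_kD$, this operation preserves dimensions, intersections and kernels of scalar matrices.

\section{Proper pairings and their generic spaces}\label{sec:generic}

\subsection{The construction}

We first isolate the structure that a $*$-regular ring gives us.

\begin{definition}[Proper pairing]
A \emph{pairing} over a field $k$ is a $k$-bilinear map $\beta\colon V\times V\to W$, where $W$ carries a $k$-linear map $*$ with $w^{**}=w$, such that $\beta(y,x)=\beta(x,y)^*$. It is \emph{proper} if $\beta(x,x)\neq0$ for all $x\ne0$.
\end{definition}

An algebra with a proper $k$-linear involution gives the proper pairing $\beta(x,y)=x^*y$. An anisotropic hermitian space is a proper pairing over the prime field. A list of $m$ symmetric bilinear forms is a pairing with $W=k^m$, and it is proper when the associated quadratic forms have no common nontrivial zero.

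\begin{definition}[Generic space]
Let $\beta\colon V\times V\to W$ be a pairing, and let $D$ be the free field on $W$ with its involution. The \emph{generic space} $H_\beta$ is the hermitian space $V\otimes_kD$ with the form
\[
\langle x\otimes\lambda,\,y\otimes\mu\rangle=\lambda^*\beta(x,y)\mu .
\]
\end{definition}

We regard $V$ as a subset of $H_\beta$. Only the linear structure of $W$ and the map $*$ enter the definition. If $W$ happens to be a ring, its multiplication is forgotten.

\begin{example}[Commuting indeterminates]\label{ex:cubic}
The rational forms
\[
X_1^2-X_0X_2,\qquad X_2^2-2X_0X_1,\qquad X_1X_2-2X_0^2
\]
have no common nontrivial rational zero, but they all vanish at $(1,\sqrt[3]{2},\sqrt[3]{4})$. By Springer's theorem \cite{Springer}, an anisotropic quadratic form stays anisotropic over an extension of odd degree. Hence the generic combination of the three forms is isotropic over $\Q(T_1,T_2,T_3)$. So the free field cannot be replaced by a field of rational functions in what follows.
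\end{example}

\subsection{Anisotropy}

The idea is to describe a hypothetical isotropic vector by linear equations. These equations and the form are then packed into one singular hermitian linear matrix, to which the following lemma applies.

\begin{lemma}[Scalar isotropic subspace]\label{lem:hollow}
Let $M=M^*$ be a linear $N\times N$ matrix whose kernel in $D^N$ is a line $\zeta D$. There is a subspace $S\subseteq k^N$ such that $\zeta\in S_D$ and $u'^{\T}Mu=0$ for all $u,u'\in S$.
\end{lemma}
\begin{proof}
Take $U,U'$ as in Theorem \ref{thm:cohn}(ii). The matrix $M$ maps $U_D$ into the $D$-span of the annihilator of $U'$, which has dimension $N-\dim U'<\dim U$. So $U_D$ meets the kernel nontrivially, and $\zeta\in U_D$. Since $u^{\T}Mu'=(u'^{\T}Mu)^*=0$ for $u\in U$ and $u'\in U'$, the same argument gives $\zeta\in U'_D$. Put $S=U\cap U'$.
\end{proof}

\begin{lemma}[Linear presentation]\label{lem:present}
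For every nonzero $x\in D^n$ there are $s\ge1$, a vector $\xi\in D^s$, a scalar $n\times s$ matrix $C$ and a linear $(s-1)\times s$ matrix $B$ such that:
\begin{enumerate}
\item $x=C\xi$;
\item the kernel of $B$ in $D^s$ is $\xi D$;
\item $\xi\notin U_D$ for every proper subspace $U\subsetneq k^s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:cohn}(i) to each coordinate of $x$ and form block sums. This gives $x=C_0A^{-1}e$, with $A$ linear and invertible and with $C_0,e$ scalar. Then
\[
B=(\,-e\mid A\,),\qquad \xi=\begin{pmatrix}1\\A^{-1}e\end{pmatrix},\qquad C=(\,0\mid C_0\,)
\]
satisfy (i) and (ii). Among all data satisfying (i) and (ii), choose one with $s$ least.

Suppose that (iii) fails. Then $\xi=J\xi_0$ for an injective scalar $s\times s_0$ matrix $J$ with $s_0<s$. The kernel of $BJ$ is $\xi_0D$, so $BJ$ has rank $s_0-1$. Keep $s_0-1$ of its rows that are left linearly independent over $D$, and replace $C$ by $CJ$. This contradicts the choice of $s$.
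\end{proof}

\begin{theorem}[Noncommutative Amer--Brumer theorem]\label{thm:AB}
The generic space of a proper pairing is anisotropic.
\end{theorem}
\begin{proof}
Any vector of $H_\beta$ lies in the $D$-span of finitely many $k$-independent vectors $v_1,\dots,v_n\in V$. Let $G$ be the matrix with entries $\beta(v_i,v_j)$. It is linear and hermitian, and properness says that
\begin{equation}\label{eq:proper}
z\in k^n\ \text{ and }\ z^{\T}Gz=0\quad\Longrightarrow\quad z=0 .
\end{equation}
Suppose that $x^*Gx=0$ for some nonzero $x\in D^n$. Take $s,\xi,B,C$ from Lemma \ref{lem:present} and put $K=C^{\T}GC$, so that $\xi^*K\xi=0$.

The matrix $B^*$ has rank $s-1$, and $\xi^*B^*=0$. Hence $B^*$ is injective, and its image is the hyperplane $\{y\in D^s:\xi^*y=0\}$. This hyperplane contains $K\xi$, so there is a unique $\eta\in D^{s-1}$ with $K\xi+B^*\eta=0$. It follows that the kernel of the linear hermitian matrix
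\[
M=\begin{pmatrix}K&B^*\\B&0\end{pmatrix}
\]
is the line spanned by $(\xi,\eta)$.

Let $S\subseteq k^s\oplus k^{s-1}$ be given by Lemma \ref{lem:hollow}. The $D$-span of the projection of $S$ to $k^s$ contains $\xi$. By Lemma \ref{lem:present}(iii), this projection is all of $k^s$. So there is a scalar $(s-1)\times s$ matrix $\Phi$ with $(z,\Phi z)\in S$ for all $z\in k^s$. Since $M$ vanishes on $S\times S$, we obtain
\begin{equation}\label{eq:syzygy}
K+B^*\Phi+\Phi^{\T}B=0 .
\end{equation}

Let $Z\subseteq k^s$ be the kernel of $\Phi$, and let $r=\dim Z$. Then $r\ge1$, and the kernel of $\Phi^{\T}$ has dimension $(s-1)-(s-r)=r-1$.

Take $z\in Z$. By \eqref{eq:syzygy} we have $(Cz)^{\T}G(Cz)=z^{\T}Kz=0$, so $Cz=0$ by \eqref{eq:proper}. Then $Kz=0$, and \eqref{eq:syzygy} gives $\Phi^{\T}Bz=0$. Thus $B$ maps the $r$-dimensional space $Z_D$ into the $(r-1)$-dimensional space $(\ker\Phi^{\T})_D$. It therefore kills a nonzero vector of $Z_D$, and so $\xi\in Z_D$. But $C$ vanishes on $Z$, which gives $x=C\xi=0$, a contradiction.
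\end{proof}

\subsection{Representations of rings}

We can now imitate the Gelfand--Naimark--Segal construction, with the inclusion of the vector space $R$ into its free field in place of a state.

\begin{theorem}[Representation theorem]\label{thm:rep}
Let $R$ be an algebra over a field $k$ with a proper $k$-linear involution. Then $R$ acts faithfully by linear maps on an anisotropic hermitian space $H$, with $\langle rx,y\rangle=\langle x,r^*y\rangle$ for all $r\in R$ and $x,y\in H$. This applies to every subdirectly irreducible $*$-regular ring.
\end{theorem}
\begin{proof}
Take $V=W=R$ and $\beta(x,y)=x^*y$. The space $H=H_\beta$ is anisotropic by Theorem \ref{thm:AB}. Left multiplication on the first factor of $R\otimes_kD$ is a faithful $D$-linear action, and $\beta(rx,y)=\beta(x,r^*y)$.

If $R$ is a subdirectly irreducible $*$-regular ring, apply Lemma \ref{lem:prime} to a nonzero element of its least nonzero ideal. Then $I=0$, so $R$ is an algebra over a prime field.
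\end{proof}

The passage from representations to artinian rings is known \cite{Micol,HS}. We include the short argument.

\begin{corollary}[Artinian generation]\label{cor:artinian}
The variety of $*$-regular rings is generated by its simple artinian members.
\end{corollary}
\begin{proof}
Suppose that $t(\bar r)\ne0$ in a $*$-regular ring $R$, where $t$ is a term in the ring operations, $*$ and $^+$. By Lemma \ref{lem:prime} and Theorem \ref{thm:rep}, we may assume that $R$ acts faithfully on an anisotropic space $H$. For a nonzero finite-dimensional $U\subseteq H$, the ring $\mathrm{End}(U)$ is simple, artinian and $*$-regular. Let $\bar r_U$ be the tuple of compressions $P_Ur_i|_U$.

We claim that for every term $s$ and every $x\in H$,
\[
s(\bar r_U)x=s(\bar r)x\qquad\text{and}\qquad s(\bar r_U)^*x=s(\bar r)^*x
\]
whenever $U$ contains a suitable finite set depending on $s$ and $x$. This is clear for variables and constants, and it is preserved by the ring operations and by $*$. For $^+$, observe that in an anisotropic space $a^+x$ is the unique $y$ such that
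\[
a^*(x-ay)=0\qquad\text{and}\qquad y=a^*z\ \text{ for some }z .
\]
These conditions involve only finitely many values of $a$ and $a^*$, so the induction hypothesis transfers them to $U$. The adjoint is handled by $(a^+)^*=(a^*)^+$.

Choosing $x$ with $t(\bar r)x\neq0$, we conclude that $t(\bar r_U)\ne0$ for some $U$.
\end{proof}

\section{Finite-dimensional generation of \texorpdfstring{$\MOL$}{MOL}}\label{sec:fd}

\begin{definition}[Certificate]
A \emph{certificate} for a normal term $t$ consists of a proper pairing $\beta\colon V\times V\to W$ between finite-dimensional spaces over a prime field, with $\dim V\le|t|$, and a subspace $A_\ell\subseteq V$ for each literal $\ell$ in the variables of $t$, such that
\[
\beta(A_x,A_{x'})=0\ \text{ for each variable }x,\qquad\text{and}\qquad t[A]\neq0 .
\]
\end{definition}

We shall prove the following for every normal term $t$:
\begin{equation}\tag{$\dagger$}\label{eq:key}
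t\text{ is satisfiable}\iff t\text{ is satisfiable in dimension at most }3,\text{ or has a certificate.}
\end{equation}
The first alternative accounts for the non-Desarguesian planes.

\subsection{Certificate \texorpdfstring{$\Rightarrow$}{implies} satisfiable}

\begin{proposition}[Realizing a certificate]\label{prop:realize}
If $t$ has a certificate, then $t$ is satisfiable in $\Lat(H)$ for an anisotropic space $H$ of dimension at most $|t|$.
\end{proposition}
\begin{proof}
Let $H=H_\beta$, which is anisotropic by Theorem \ref{thm:AB}. Interpret each variable $x$ as the $D$-span $b_x$ of $A_x$. Then $A_x\subseteq b_x$ and $A_{x'}\subseteq b_x^\perp$. By monotonicity, the value of $t$ contains $t[A]\ne0$.
\end{proof}

\subsection{Satisfiable \texorpdfstring{$\Rightarrow$}{implies} certificate}

An arbitrary MOL need not have a frame, so we first pass to an interval or to a quotient.

\begin{lemma}[Frame lemma]\label{lem:frame}
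A satisfiable normal term is satisfiable in a MOL of dimension at most $3$, or in a MOL with an $n$-frame for some $n\ge4$.
\end{lemma}
\begin{proof}
Let $t(\bar a)\ne0$ in $L$. Choose a point $p\le t(\bar a)$ as in Section \ref{sec:frink}, and let $\Pi$ be its $\approx$-class.

\emph{Case 1: $\Pi$ does not contain four independent points.} Let $w$ be the join of a maximal independent subset of $\Pi$. Then $[0,w]$ has height at most $3$, and its points are exactly the members of $\Pi$. The map $a\mapsto a\wedge w$ from $L$ to $[0,w]$ preserves meets. It also preserves joins, because by Lemma \ref{lem:frink} every point below $(a\vee b)\wedge w$ lies below $(a\wedge w)\vee(b\wedge w)$. Its kernel $\theta$ is therefore a congruence of the MOL $L$. The quotient $L/\theta$ has dimension at most $3$, and $t$ is satisfiable in it because $t(\bar a)\wedge w\ge p$.

\emph{Case 2: $\Pi$ contains four independent points.} For $u\in L$ and a normal term $s$, let $s^u$ be the value of $s$ in the MOL $[0,u]$ at the elements $a_i\wedge u$. We claim that for each $q\in\Pi$ with $q\le s(\bar a)$, there is a finite $Y\subseteq\Pi$ such that $q\le s^u$ whenever $u$ lies above every point of $Y$.

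For a literal take $Y=\{q\}$, noting that $a_i'\wedge u\le(a_i\wedge u)'\wedge u$. For a meet take the union of the two sets. For a join, either $q$ lies below one of the two joinands, or Lemma \ref{lem:frink} splits $q$ into two points of $\Pi$ and we take the union of their sets. This proves the claim.

Fix such a set $Y$ for $p$ and $t$. Starting from four independent points of $\Pi$ and adding points of $Y$, we find independent $p_1,\dots,p_n\in\Pi$, with $n\ge4$, whose join lies above $Y$. For $i\ge2$, let $q_i$ be a third point below $p_1\vee p_i$. By the description of joins and meets of filters, there are independent elements $e_i\in p_i$, and elements $f_i\in q_i$, such that $f_i\wedge e_1=f_i\wedge e_i=0$. Put
\[
c_1=e_1\wedge\bigwedge_{i\ge2}(e_i\vee f_i),\qquad c_i=e_i\wedge(c_1\vee f_i)\quad(i\ge2).
\]
Since $p_1\le p_i\vee q_i$ and $p_i\le p_1\vee q_i$ for $i\geq 2$, we have $p_j\le c_j$ for all $j$. The $c_j$ are independent, and by modularity
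\[
c_i\vee f_i=(e_i\vee f_i)\wedge(c_1\vee f_i)=c_1\vee f_i .
\]
Hence $f_i\wedge(c_1\vee c_i)$ is a common complement of $c_1$ and $c_i$ in $[0,c_1\vee c_i]$. So the $c_j$ form an $n$-frame of $[0,u]$, where $u=c_1\vee\dots\vee c_n$. As $u$ lies above $Y$, we have $t^u\ge p$, and thus $t^u\neq0$.
\end{proof}

\begin{lemma}[Extracting a certificate]\label{lem:extract}
If a normal term $t$ is satisfiable in $\Lat(R)$ for a $*$-regular ring $R$, then $t$ has a certificate.
\end{lemma}
\begin{proof}
Let $J_\ell$ be the right ideal which is the value of the literal $\ell$, and choose $0\ne v\in t[J]$. Take witnesses $Y_\ell\subseteq J_\ell$ for $v$ as in Lemma \ref{lem:witness}, and an ideal $I$ as in Lemma \ref{lem:prime}. Let $k$ be the prime field of $R/I$.

Let $A_\ell$ be the $k$-span of the image of $Y_\ell$ in $R/I$, and let $V=\sum_\ell A_\ell$. Then $\dim V\le|t|$. Put $\beta(y,z)=y^*z$ for $y,z\in V$, and let $W$ be the span of these products. This is a proper pairing. We have $\beta(A_x,A_{x'})=0$ because $J_{x'}=J_x'$. Finally, $t[A]$ contains the image of $v$, which is nonzero.
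\end{proof}

\begin{theorem}\label{thm:main}
The equivalence \eqref{eq:key} holds. Every satisfiable normal term $t$ is satisfiable in a MOL of dimension at most $\max(3,|t|)$. In particular, $\MOL$ is generated by its finite-dimensional members.
\end{theorem}
\begin{proof}
Lemma \ref{lem:frame}, Theorem \ref{thm:vN} and Lemma \ref{lem:extract} give the forward implication of \eqref{eq:key}. Proposition \ref{prop:realize} gives the converse, together with the bound on the dimension.
\end{proof}

\section{Equivalence with Hilbert's tenth problem over \texorpdfstring{$\Q$}{Q}}\label{sec:h10}

A rational pairing is proper when certain quadratic forms have no common nontrivial rational zero. We now show that every question about rational zeros arises in this way from a term.

\subsection{Encoding Gram systems}

\begin{definition}[Gram system]
A \emph{Gram system} in the unknowns $u_1,\dots,u_n$ is a finite list of equations
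\[
\sum_{i,j}c_{ij}\,\beta(u_i,u_j)=0\qquad(c_{ij}\in\Z).
\]
It is \emph{solvable} if some proper pairing, over some field, has vectors which satisfy the equations and of which the first is nonzero.
\end{definition}

\begin{lemma}[Adjoining a vector]\label{lem:adjoin}
Let $\beta\colon V\times V\to W$ be a proper pairing and let $\varphi\colon V\to W$ be linear. Then $\beta$ extends to a proper pairing on $V\oplus kz$ with $\beta(z,x)=\varphi(x)$ for all $x\in V$.
\end{lemma}
\begin{proof}
Enlarge $W$ to $W\oplus k\omega$ with $\omega^*=\omega$. Put $\beta(x,z)=\varphi(x)^*$ and $\beta(z,z)=\omega$. The $\omega$-coordinate of $\beta(x+\lambda z,x+\lambda z)$ is $\lambda^2$, so the extension is proper.
\end{proof}

For a set $I$ of indices, write $u_I=\sum_{i\in I}u_i$.

\begin{lemma}[Normal form]\label{lem:normal}
From a Gram system one can compute another, solvable exactly when the first is, all of whose equations have the form $\beta(u_I,u_J)=0$.
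\end{lemma}
\begin{proof}
Write an equation as $\sum_i\beta(u_i,r_i)=0$, where $r_i=\sum_jc_{ij}u_j$. Introduce new unknowns $p_i,q_i$, and replace the equation by
\[
\beta(u_i-p_i,r_i)=0,\quad \beta(p_i,r_i-q_i)=0,\quad \beta(p_i,q_j)=0\ \ (i\ne j),\quad
\beta\Big(\sum_ip_i,\sum_iq_i\Big)=0 .
\]
The first two families say that $\beta(u_i,r_i)=\beta(p_i,r_i)=\beta(p_i,q_i)$, so the new equations imply the old one. Conversely, suppose the old one holds in $V$. By Lemma \ref{lem:adjoin}, adjoin vectors $p_i$ with $\beta(p_i,x)=\beta(u_i,x)$ for $x\in V$, and then vectors $q_j$ with $\beta(p_i,q_j)=\delta_{ij}\beta(u_i,r_i)$. These satisfy the new equations.

Now every equation says that two integer combinations of unknowns are orthogonal. Let $m\ge1$ bound the absolute values of the coefficients. Replace each unknown $u$ by unknowns $u^+_a,u^-_a$ for $1\le a\le m$, subject to $\beta(u^+_a+u^-_b,u^+_a+u^-_b)=0$ for all $a,b$. By properness, this says that all $u_a^+$ are equal and that all $u^-_b$ are their negative. Every integer combination that occurs can then be written as a sum of distinct unknowns.
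\end{proof}

\begin{proposition}[The term of a Gram system]\label{prop:term}
From a Gram system $\Sigma$ one can compute a term $t_\Sigma$ which is satisfiable if and only if $\Sigma$ is solvable. If $t_\Sigma$ is satisfiable in $\Lat(H)$, then $\Sigma$ is solvable in $H$ itself.
\end{proposition}
\begin{proof}
Assume that $\Sigma$ is in the form of Lemma \ref{lem:normal}, with $n\ge4$ unknowns. We obtain the $u_i$ as projections of pairwise orthogonal vectors, as in a Naimark dilation. Use variables $h,x_1,\dots,x_n$, and a variable $y_c$ for each equation $c$, which we write as $\beta(u_{I_c},u_{J_c})=0$. Define
\[
E_i=x_i\wedge\bigwedge_{j\ne i}x_j',\qquad E_I=\bigvee_{i\in I}E_i,\qquad
\sigma(I,y)=\Big(E_I\wedge\big((h\wedge y)\vee h'\big)\Big)\vee E_{[n]\setminus I},
\]
\[
s=E_{[n]}\wedge\bigwedge_c\big(\sigma(I_c,y_c)\wedge\sigma(J_c,y_c')\big),
\qquad \pi_a(b)=a\wedge(a'\vee b),
\]
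where $[n]=\{1,\dots,n\}$. In $\Lat(H)$, the subspace $\pi_a(b)$ is the image of $b$ under $P_a$. With five further variables, put
\[
d=f\wedge\bigvee_{i=1}^4g_i\wedge\Big(\bigvee_{i=1}^4\Big(f\wedge\bigvee_{j\ne i}g_j\Big)\Big)',
\]
the meet of $f$, of $\bigvee_i g_i$ and of the displayed complement. This term measures the failure of Huhn's $3$-distributive law \cite{Huhn}. Finally, let
\[
t_\Sigma=d\wedge\pi_h(\pi_{E_1}(s)).
\]

Suppose that $t_\Sigma$ is satisfiable. In dimension at most $3$, one of the four $g_i$ lies below the join of the others, so $d=0$. By \eqref{eq:key} and Proposition \ref{prop:realize}, $t_\Sigma$ is therefore satisfiable in some $\Lat(H)$.

For any such $H$, choose $w\in s$ with $P_hP_{E_1}w\ne0$. The $E_i$ are pairwise orthogonal, so $w$ has a unique decomposition $w=\sum_i w_i$ with $w_i\in E_i$. Put $u_i=P_hw_i$, so that $u_1\ne0$. If $w\in\sigma(I,y)$, then uniqueness gives $w_I\in(h\wedge y)\vee h'$, and hence $u_I\in y$. Thus $u_{I_c}\in y_c$ and $u_{J_c}\in y_c'$ for every $c$, and the $u_i$ solve $\Sigma$.

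Conversely, let $u_1,\dots,u_n$ solve $\Sigma$ in a proper pairing, with $u_1\ne0$. We may assume that they span $V$. By Lemma \ref{lem:adjoin}, adjoin vectors $z_1,\dots,z_n$, orthogonal to $V$, such that $\beta(z_i,z_j)=-\beta(u_i,u_j)$ for $i\ne j$. The vectors $w_i=u_i+z_i$ are then pairwise orthogonal. The generic space $H$ of the enlarged pairing is anisotropic, and its dimension is finite and at least $4$. In $\Lat(H)$ put
\[
h=V\otimes_kD,\qquad x_i=w_iD,\qquad y_c=u_{I_c}D .
\]
Then $E_i=x_i$. We have $u_{I_c}\in h\wedge y_c$ and $u_{J_c}\in h\wedge y_c'$, and every $z_i$ lies in $h'$. Hence $\sum_iw_i\in s$, and so $u_1\in\pi_h(\pi_{E_1}(s))$.

Write $u_1$ as a sum of four linearly independent vectors of $H$, let $g_1,\dots,g_4$ be their spans, and put $f=u_1D$. Then $d=f$, so the value of $t_\Sigma$ contains $u_1$.
\end{proof}

\subsection{From polynomials to identities}

The next lemma uses R.~M.~Robinson's device for passing to homogeneous equations; see \cite[Ch.~7]{Mat}.

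\begin{lemma}[Homogenization]\label{lem:homog}
From an integer polynomial $f$ one can compute integer quadratic forms $q_1,\dots,q_m$ in variables $X_0,\dots,X_n$ such that:
\begin{enumerate}
\item if $f$ has a rational zero, the forms have a common rational zero with $X_0=1$;
\item if $f$ has no rational zero, their only common rational zero is $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Introduce variables for products, so that $f=0$ becomes a system of equations of degree at most $2$ in $X_1,\dots,X_r$. Homogenize them to degree $2$ using $X_0$. With six more variables, add the forms
\[
Y_1^2-2Y_2^2-X_0^2\qquad\text{and}\qquad Y_1^2-\sum_{i=1}^rX_i^2-\sum_{i=1}^4Z_i^2 .
\]
Consider a common rational zero. If $X_0\neq0$, it gives a rational zero of $f$. If $X_0=0$, then $Y_1=Y_2=0$, and then all coordinates vanish. This proves (ii). For (i), Pell's equation $Y_1^2-2Y_2^2=1$ has solutions with $Y_1$ arbitrarily large, and every nonnegative rational is a sum of four rational squares.
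\end{proof}

Let $b_1,\dots,b_m$ be the symmetric bilinear forms on $\Q^{n+1}$ with $b_l(x,x)=q_l(x)$, and let $e_0,\dots,e_n$ be the standard basis. Let $\mathcal N$ be the space of rational matrices $(c_{ij})$ such that $\sum_{i,j}c_{ij}b_l(e_i,e_j)=0$ for all $l$. Compute a basis of $\mathcal N$ consisting of integer matrices.

\begin{definition}[The system of a polynomial]
The Gram system $\Sigma_f$ has unknowns $v_1,v_2,v_3,u_0,\dots,u_n$, with $v_1$ first, and the equations
\begin{align}
\beta(v_i,v_j)&=\delta_{ij}\,\beta(v_1,v_1)&&(1\le i,j\le3),\label{eq:v}\\
\beta(u_j,v_1)&=\delta_{j0}\,\beta(v_1,v_1)&&(0\le j\le n),\label{eq:uv}\\
\textstyle\sum_{i,j}c_{ij}\,\beta(u_i,u_j)&=0&&(c\text{ in the basis of }\mathcal N).\label{eq:u}
\end{align}
\end{definition}

\begin{proposition}[Correctness of the encoding]\label{prop:dioph}
The system $\Sigma_f$ is solvable if and only if $f$ has no rational zero.
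\end{proposition}
\begin{proof}
Suppose that $f$ has no rational zero. On $V=\Q^{n+1}\oplus\Q^3$, define a symmetric pairing with values in $\Q^{m+1}$ by
\[
\beta\big((x,y),(\tilde x,\tilde y)\big)=\big(b_1(x,\tilde x),\dots,b_m(x,\tilde x),\ y\cdot\tilde y+x_0\tilde y_1+\tilde x_0y_1\big).
\]
If $(x,y)$ pairs to zero with itself, then $x=0$ by Lemma \ref{lem:homog}(ii), and then $y=0$. So $\beta$ is proper. The standard basis vectors $u_j$ of $\Q^{n+1}$ and $v_i$ of $\Q^3$ satisfy \eqref{eq:v}--\eqref{eq:u}.

Now suppose that $f$ has a rational zero. Consider vectors satisfying the equations in a proper pairing over a field $k$. We show that $\beta(v_1,v_1)=0$, and hence that $v_1=0$.

If $k$ has characteristic $p>0$, choose $a,b\in\mathbb F_p$ with $1+a^2+b^2=0$. By \eqref{eq:v}, the vector $v_1+av_2+bv_3$ pairs to zero with itself, so it is zero. Pairing it with $v_1$ gives $\beta(v_1,v_1)=0$.

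If $k$ has characteristic $0$, let $x$ be a common rational zero of the $q_l$ with $x_0=1$. The matrix $(x_ix_j)$ lies in $\mathcal N$. By \eqref{eq:u}, the vector $\sum_jx_ju_j$ pairs to zero with itself, so it is zero. Pairing it with $v_1$ and using \eqref{eq:uv} gives $\beta(v_1,v_1)=0$.
\end{proof}

\begin{corollary}\label{cor:lower}
An integer polynomial $f$ has a rational zero if and only if the identity $t_{\Sigma_f}=0$ holds in every MOL.
\end{corollary}

\subsection{From identities to polynomials}

For the converse reduction we must also handle the first alternative in \eqref{eq:key}. This is done by the usual free completion of a partial plane.

\begin{lemma}[Planes]\label{lem:planes}
The terms satisfiable in dimension at most $3$ form a recursively enumerable set.
\end{lemma}
\begin{proof}
After multiplying by a finite Boolean algebra, we may assume that the dimension is exactly $3$. The atoms of such a MOL, with orthogonality as adjacency, form a \emph{friendship graph}: any two distinct vertices $p,q$ have exactly one common neighbour, namely $(p\vee q)'$.

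Conversely, take a friendship graph with at least three vertices. Form a bounded poset with an atom $p$ and a coatom $p'$ for each vertex, where $p\le q'$ if and only if $p$ and $q$ are adjacent. Two distinct atoms lie below exactly one coatom, and dually. So this is a lattice satisfying the dimension formula, and it is a MOL of dimension $3$.

The evaluation of a term uses only finitely many vertices, their adjacencies, and common neighbours of pairs of them. It therefore takes place in a finite induced subgraph, in which any two vertices have at most one common neighbour.

Every finite graph with this last property is an induced subgraph of a friendship graph. Indeed, for a pair with no common neighbour, add a new vertex adjacent to just that pair. This preserves the property, and we repeat the step so that every pair is eventually treated. It thus suffices to enumerate these finite graphs, together with the assignments under which the evaluation of a given term is defined throughout and has a nonzero result.
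\end{proof}

\begin{theorem}\label{thm:h10}
The equational theory of $\MOL$ is Turing equivalent to $\HQ$.
\end{theorem}
\begin{proof}
Corollary \ref{cor:lower} is a many-one reduction of $\HQ$ to the equational theory.

For the other direction, the unsatisfiable terms are recursively enumerable, because $\MOL$ is defined by finitely many identities. So it suffices to enumerate the satisfiable normal terms with an oracle for $\HQ$. By \eqref{eq:key} and Lemma \ref{lem:planes}, we only need to recognize certificates.

A candidate certificate is given by finitely many matrices over a prime field, and every condition except properness is decided by linear algebra. Over $\mathbb F_p$, properness is a finite check. Over $\Q$, it fails exactly when the equations $\beta(x,x)=0$ have a solution with some coordinate equal to $1$. By taking sums of squares, this is decided by finitely many oracle queries.
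\end{proof}

\section{Discussion and open problems}\label{sec:open}

\subsection{Subvarieties}

The finite-dimensional lattice produced in Section \ref{sec:fd} is built over a new division ring. Nothing in the proof places it in the variety generated by the lattice we started from. The following therefore remains open.

\begin{problem}[Generation of subvarieties]
Is every subvariety of $\MOL$ generated by its finite-dimensional members?
\end{problem}

This is closely related to the conjecture of Bruns \cite{Bruns} that a variety of MOLs either is generated by lattices of dimension at most $2$ or contains an orthocomplemented projective plane.

\subsection{Smaller division rings}

Free fields on at least two generators are infinite-dimensional over their centres, and Example \ref{ex:cubic} shows that the obvious commutative substitute does not work. We do not know what happens in between.

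\begin{problem}[Finite-dimensional coefficients]
Is every identity which fails in some $\Lat(H)$ already refuted by an anisotropic space over a division ring that is finite-dimensional over its centre?
\end{problem}

\subsection{Few variables}

The number of variables in $t_{\Sigma_f}$ grows with $f$. Theorem \ref{thm:h10} thus determines the degree of the word problem for the free MOL on countably many generators.

\begin{problem}[Three generators]
What is the Turing degree of the word problem for the free MOL on three generators?
\end{problem}

\section{Methodology and context}\label{sec:method}

The proofs and the text were produced by a language model, and they have not been formally verified. Apart from textbook facts, the main theorems rest on two imported results: von Neumann's coordinatization theorem (Theorem \ref{thm:vN}) and Cohn's description of the free field (Theorem \ref{thm:cohn}). Corollary \ref{cor:atomic} also uses the theorem of Herrmann and Roddy. The arguments with points and finite witnesses follow \cite{Frink,HR99,HR00}. The step that we believe to be new, and on which all three main theorems depend, is Theorem \ref{thm:AB}.

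\end{document}
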